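\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\d{\,\mathrm{d}}
\let\e=\varepsilon
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\esssup}{ess\,sup}
\allowdisplaybreaks

\begin{document}
\title[Compressible limit of renormalized solutions]{Compressible Euler--Poisson Limit of Renormalized Solutions to the Vlasov--Poisson--Boltzmann System without Angular Cutoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

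\begin{abstract}
Whether renormalized solutions of the Boltzmann equation in three space dimensions converge to solutions of the compressible Euler equations is a long-standing question. We prove this convergence for the Boltzmann equation and the one-species Vlasov--Poisson--Boltzmann system with Maxwellian molecules and no angular cutoff. It holds with a rate, on the whole life span of any $C^1$ fluid solution. The data must be close to the local Maxwellian in relative entropy, by a power of the Knudsen number, and must lie above a finite-energy tail whose amplitude may be smaller than every such power. No uniform bound on the solutions is assumed. The result extends to all $-3<\gamma\le1$ and $0<s<1$ if the kinetic factor of the kernel is frozen above a relative speed that may exceed every negative power of the Knudsen number. The main step is an $L^p$ estimate, with $p>1$, for solutions of arbitrary size.
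\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of the Problem}

We consider the Vlasov--Poisson--Boltzmann (VPB) system in the hyperbolic scaling,
\begin{equation}\label{VPB}
\left\{\begin{aligned}
&\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\frac1\e Q(F,F),\qquad F|_{t=0}=F_0,\\
&E=-\nabla_x\phi,\qquad-\Delta_x\phi=\lambda\Big(\int_{\R^3}F\d v-1\Big).
\end{aligned}\right.
\end{equation}
Here $F(t,x,v)\ge0$ has total mass one, $x\in\T^3=\R^3/\mathbb Z^3$, $v\in\R^3$, and $\e\in(0,1]$ is the Knudsen number. The value $\lambda=1$ describes charged particles in a neutralizing background, and $\lambda=0$ gives the Boltzmann equation. The collision operator is
\[
Q(F,G)=\iint_{\R^3\times\mathbb S^2}B\,(F_*'G'-F_*G)\d v_*\d\sigma,\qquad
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\quad v_*'=v+v_*-v',
\]
where $F'_*=F(v'_*)$, and so on. Let $\vartheta$ be the angle between $v-v_*$ and $\sigma$. We take $B=\Phi(|v-v_*|)\,b(\cos\vartheta)$ and make two assumptions.
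\begin{itemize}
\item The angular factor is supported in $\vartheta\le\pi/2$, where $c_b\vartheta^{-2-2s}\le b\le c_b^{-1}\vartheta^{-2-2s}$ for some $c_b>0$ and $0<s<1$.
\item The kinetic factor is $\Phi(|z|)=\min\{|z|,R_0\}^\gamma$, with $-3<\gamma\le1$ and $1\le R_0<\infty$.
\end{itemize}
For $\gamma=0$ the threshold plays no role, and we take $R_0=1$. In particular, $\gamma=0$ and $s=1/4$ gives the exact kernel of the potential $|x|^{-4}$ (Maxwellian molecules). For $\gamma\ne0$ the kernel is the usual one up to the relative speed $R_0$, which may depend on $\e$.

Hydrodynamic limits have been studied in two frameworks. The first is that of smooth perturbative solutions. In the diffusive scaling, Xu--Zhou--Li \cite{XZL} derived the incompressible Navier--Stokes--Fourier--Poisson system from the two-species non-cutoff VPB system, for all $\gamma>-3$ and $0<s<1$ and small data in weighted Sobolev spaces. Electromagnetic fields are treated in \cite{XZGW,LXZ}. In the hyperbolic scaling, the compressible Euler limit goes back to Nishida \cite{Ni} and Caflisch \cite{Ca}. Guo--Jang \cite{GJ} obtained the Euler--Poisson limit by Hilbert expansion, and \cite{LLXZ,YZW} cover other kernels and couplings. These results require the solution, or its remainder, to be small in a strong norm.

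The second framework is that of renormalized solutions \cite{DL89,AV}, which exist for all data of finite mass, energy and entropy. The program of Bardos--Golse--Levermore \cite{BGL} asks for fluid limits of such solutions. It has succeeded at small Mach number: see Golse--Saint-Raymond \cite{GSR} and Ars\'enio \cite{Ar} for the Navier--Stokes limit, Lions--Masmoudi \cite{LM} and Saint-Raymond \cite{SR03} for the incompressible Euler limit, and Ars\'enio--Saint-Raymond \cite{AS} for plasmas.

The compressible Euler limit is the outstanding case of this program; see \cite{SR}. The usual relative entropy argument needs local conservation of energy and a bound on the cubic velocity moment, and neither is known. The cubic moment also forced Olla--Varadhan--Yau \cite{OVY} to modify the kinetic energy of their particle system. Berthelin--Vasseur \cite{BV} treat a kinetic model with an isentropic limit, and Alves \cite{Al} gives an a priori estimate for smooth solutions of the BGK model.

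In this paper we prove the compressible limit for renormalized solutions of \eqref{VPB} in three dimensions, with no symmetry and under quantitative hypotheses on the data alone. We do so by showing that the solutions belong to $L^p$ for some $p>1$. To our knowledge, neither result was available for any kernel in this setting. The known smoothing effect for large data concerns bounded functions of $F$ \cite{AM}, while the bound of Silvestre \cite{Sil} assumes pointwise control of the hydrodynamic fields.

\subsection{Notations}

Constants $c,C>0$ do not depend on $\e$, $R_0$, or the parameters $\eta,\nu$ introduced below, except in Section \ref{sec-ex}. We write $\la v\ra=(1+|v|^2)^{1/2}$ and
\[
\rho_F=\int F\d v,\qquad m_F=\int vF\d v,\qquad e_F=\int\la v\ra^2F\d v,\qquad I(F)=4\int|\nabla_v\sqrt F|^2\d v .
\]
The entropy dissipation is
\[
D(F)=\frac14\iiint B(F'F_*'-FF_*)\log\frac{F'F'_*}{FF_*}\ \ge\ \iiint B\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2 .
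\]
The total energy is $\mathcal E=\frac12\iint|v|^2F+\frac12\int|E|^2$, and $\mathbb M(E)=E\otimes E-\frac12|E|^2\mathbb I$ is the Maxwell stress. Electric potentials have mean zero. We put
\[
\tau_1=\cos(\vartheta/2),\qquad\tau_2=\sin(\vartheta/2),\qquad b_n=b\one_{\vartheta\ge1/n},\qquad\Phi_r(|z|)=\min\{1,|z|/r\}^\gamma .
\]
Thus $\Phi=R_0^\gamma\Phi_{R_0}$. The symbols $Q^r$ and $D^r$ refer to the kernel $\Phi_rb$, and $Q^r_n$ to $\Phi_rb_n$.

Let $\mathscr B$ be the set of bounded concave functions $\beta\in C^2([0,\infty))$ with $\beta(0)=0$. For $\beta\in\mathscr B$ we use the decomposition of Alexandre--Villani \cite{AV},
\begin{equation}\label{AVdec}
\beta'(F)Q(F,F)=\big(F\beta'(F)-\beta(F)\big)\,\mathcal S*F+Q(F,\beta(F))+\mathcal R_\beta,
\end{equation}
where
\begin{align*}
\mathcal S(z)&=\int b\,\big[\tau_1^{-3}\Phi(|z|/\tau_1)-\Phi(|z|)\big]\d\sigma,\\
\mathcal R_\beta&=\iint BF'_*\big[\beta(F)+\beta'(F)(F'-F)-\beta(F')\big]\d v_*\d\sigma\ge0 .
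\end{align*}
The middle term of \eqref{AVdec} acts on a test function $\psi$ as $\iint F_*\beta(F)\int B(\psi'-\psi)\d\sigma$. For a cutoff kernel \eqref{AVdec} is an identity. In general it defines the left-hand side.

\subsection{Main Results}

We consider data $F_0\ge0$ with
\begin{equation}\label{data}
\iint F_0=1,\qquad\iint F_0\big(\la v\ra^2+|\log F_0|\big)+\int|E_0|^2\le K_0,
\end{equation}
which satisfy, for some $k>1$ and $0<\eta\le1$,
\begin{equation}\label{tail}
F_0(x,v)\ge\eta\,\la v\ra^{-5}\log^{-k}(e+|v|).
\end{equation}
The next definition contains a parameter $\nu\in[0,1]$ that is needed only in the existence proof. By an entropy solution of \eqref{VPB} we mean one with $\nu=0$.

\begin{definition}\label{def}
A function $F\ge0$ of unit mass, with $E$ as in \eqref{VPB}, is an entropy solution with parameter $\nu$ if the following holds on every bounded time interval. The quantities in \eqref{data} are essentially bounded in time, the functions $\la v\ra F\log F$, $D(F)$ and $\nu I(F)$ are integrable, and there are measures $\mathfrak R_t$ on $\T^3$ with values in the nonnegative symmetric matrices such that
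\begin{align}
&(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v-\nu\Delta_v)\beta(F)\ge\e^{-1}\beta'(F)Q(F,F)\quad\text{for all }\beta\in\mathscr B,\label{S1}\\
&\partial_t\rho_F+\dv m_F=0,\qquad\partial_tm_F+\dv\Big(\int v\otimes vF\d v+\mathfrak R\Big)=\dv\mathbb M(E)+E,\label{S2}\\
&\mathcal E(t)+\tfrac12\tr\mathfrak R_t(\T^3)\le\mathcal E(0)+3\nu t\quad\text{for a.e. }t,\label{S3}\\
&\partial_t\int F\log F\d v+\dv\int vF\log F\d v+\e^{-1}D(F)+\nu I(F)\le0.\label{S4}
\end{align}
The differential relations are meant in the sense of distributions, with initial values computed from $F_0$.
\end{definition}

For $\nu=0$, \eqref{S1} and conservation of mass define the renormalized solutions with defect measure of \cite{AV}. The momentum defect $\mathfrak R$ is that of \cite{LM}. The right-hand side in \eqref{S2} is a weak form of $\rho_FE$.

Our first result concerns data of any size.

\begin{theorem}[Global existence and integrability]\label{thm1}
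Let $F_0$ satisfy \eqref{data} and \eqref{tail}. Then \eqref{VPB} has a global entropy solution. For every entropy solution and every $T>0$,
\begin{equation}\label{Lp}
\int_0^T\!\!\iint F^p\d v\d x\d t\le\frac{CR_0^3}{\e\sqrt\eta},\qquad p=1+\frac{s}{30(k+7)},
\end{equation}
where $C$ depends only on $T$, $K_0$, $k$, $\gamma$ and $b$.
\end{theorem}

The limiting system is the compressible Euler--Poisson system. With $D_t=\partial_t+u\cdot\nabla$, it reads
\begin{equation}\label{EP}
\left\{\begin{aligned}
&D_t\rho+\rho\dv u=0,\qquad\rho D_tu+\nabla(\rho\theta)=\rho\bar E,\qquad D_t\theta+\tfrac23\theta\dv u=0,\\
&\bar E=-\nabla\bar\phi,\qquad-\Delta\bar\phi=\lambda(\rho-1).
\end{aligned}\right.
\end{equation}
For a solution of \eqref{EP}, let $M=\rho(2\pi\theta)^{-3/2}e^{-|v-u|^2/(2\theta)}$ and
\[
h=\int\Big(F\log\frac FM-F+M\Big)\d v,\qquad\mathcal H(t)=\int\Big(\theta h+\frac12|E-\bar E|^2\Big)\d x .
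\]

\begin{theorem}[Hydrodynamic limit]\label{thm2}
Let $(\rho,u,\theta)\in C^1([0,T]\times\T^3)$ solve \eqref{EP}, with $\rho,\theta>0$ and $\int\rho=1$. Let $F_0$ have unit mass, satisfy \eqref{tail}, and have $\mathcal H(0)\le1$. Then every entropy solution of \eqref{VPB} satisfies
\begin{equation}\label{main}
\esssup_{0<t<T}\mathcal H(t)+\frac1\e\int_0^T\!\!\int D(F)\le C\big(\mathcal H(0)+\e\big)\exp\bigg(C\sqrt{\log\frac{2R_0}{\e\eta}}\bigg),
\end{equation}
where $C$ depends only on $T$, $k$, $\gamma$, $b$ and the fluid solution. In particular, suppose that $\mathcal H(0)\le\e^a$ for some $a\in(0,1]$ and that $\log(R_0/\eta)=o(|\log\e|^2)$ as $\e\to0$. Then
\begin{equation}\label{rate}
\|\la v\ra^2(F-M)\|_{L^\infty(0,T;L^1_{x,v})}+\|E-\bar E\|_{L^\infty(0,T;L^2_x)}\le\e^{a/2-o(1)} .
\end{equation}
\end{theorem}

\begin{remark}
Condition \eqref{tail} can be met by a perturbation beyond all orders in $\e$. Let $F^\sharp$ be the tail in \eqref{tail}, normalized to unit mass. It has finite energy. Replacing any datum $F_0$ by $(1-\tau)F_0+\tau F^\sharp$ increases $\mathcal H(0)$ by at most $C\tau$, by convexity. The choice $\tau=1/R_0=\exp(-|\log\e|^{3/2})$ is allowed in \eqref{rate}. No upper bound, regularity or higher moment is required of the data, and the fluid solution may be arbitrarily large.
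\end{remark}

\begin{remark}
The general problem is not settled here. We do not remove \eqref{tail}, we do not reach $R_0=\infty$ when $\gamma\neq0$, and \eqref{main} gives convergence only if $\mathcal H(0)$ tends to zero at a sufficient rate. Shocks are not treated. The proof uses that the Coulomb force is repulsive, so it does not cover two species of opposite charge.
\end{remark}

\subsection{Difficulties and Innovations}

\subsubsection{The cubic moment}
The weight $\theta$ in $\mathcal H$ makes the coefficient of $|v|^2F$ constant. This is the relative energy of Feireisl--Novotn\'y \cite{FN}, used for the Euler system by B\v rezina--Feireisl \cite{BF}. It replaces the energy flux by the entropy flux $\int vF\log F\d v$. Where $F\le e^\Lambda$, this flux costs only a factor $\sqrt\Lambda$ in Gronwall's inequality. It therefore suffices to bound $F$ in some $L^p$ by a power of $1/\e$.

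\subsubsection{Cold and dense regions}
Serre's compensated integrability \cite{Se1,Se2} shows that very dense gas must be cold. Grazing collisions with fast particles heat cold gas and produce entropy at a large rate. Together these facts give an $L^p$ bound, provided fast particles are present \emph{inside} the dense regions. This is the main difficulty. Such regions have tiny volume, and they stop the particles that enter them. A lower bound that holds off a set of small Lebesgue measure is of no use; we need one that holds off a set of small \emph{mass}.

\subsubsection{The recoil cascade}
A particle that hits a target at rest leaves with a fraction $\tau_1$ of its speed, and the target recoils with the fraction $\tau_2$. Since $\tau_1^2+\tau_2^2=1$, the profile $|v|^{-5}$ is stationary for this process when $\Phi$ is constant, whatever the density of the targets. Cascades of this kind are familiar from the theory of sputtering \cite{Sig}, and the slow relaxation of such tails is known for the homogeneous equation \cite{Bo,CL}.

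We use the profile as a lower barrier on the range $L^2\le|v|\le L^2e^{2L}$. A deficit below the barrier can enter essentially only from the top of the range. There the transport is so fast that velocity averaging makes the deficit almost independent of $x$. Only gas of density at least $e^{cL}$ escapes this argument, and the entropy bounds its mass by $C/L$. The barrier carries energy proportional to $L$, so its amplitude loses only a power of $L$.

\medskip
Section \ref{sec-nl} contains the preliminary lemmas and the estimates on the collision term. Section \ref{sec-ap} proves \eqref{Lp}, Section \ref{sec-ex} constructs the solutions, and Section \ref{sec-lim} proves Theorem \ref{thm2}.

\section{Nonlinear Estimates}\label{sec-nl}

\subsection{Preliminary Lemmas}

Fix $v_*$ and $\vartheta$, and let a bar denote the average over the azimuthal angle. We have $|v'-v|=\tau_2|v-v_*|$ and $\overline{v'-v}=-\tau_2^2(v-v_*)$. Set
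\[
v_1=v+\frac{\tau_2}{\tau_1}|v-v_*|\mathbf e,\qquad v_2=v+\frac{\tau_1}{\tau_2}|v-v_*|\mathbf e,
\]
where $\mathbf e$ runs over the unit circle orthogonal to $v-v_*$. Then $|v_i-v_*|=|v-v_*|/\tau_i$, and the usual changes of variables take the form
\begin{equation}\label{cov}
\int f(v)\overline{\psi(v')}\d v=\tau_1^{-3}\int\overline{f(v_1)}\psi(v)\d v,\qquad
\int f(v)\overline{\psi(v'_*)}\d v=\tau_2^{-3}\int\overline{f(v_2)}\psi(v)\d v .
\end{equation}
Indeed, in polar coordinates about $v_*$ each map multiplies the radius by $\tau_i$ and turns the direction by a fixed angle. Averaging over circles of fixed angular radius is self-adjoint on $L^2(\mathbb S^2)$.

The first lemma is a form of the bounds in \cite{AV}.

\begin{lemma}\label{lemAV}
Let the kernel be $\Phi_r\tilde b$ or $\min\{\Phi_r,n\}\tilde b$, with $0\le\tilde b\le b$. Let $\beta\in\mathscr B$, and let $\psi\in C^2$ be supported in a fixed ball. Then the first two terms on the right of \eqref{AVdec}, integrated against $\psi$, are bounded by
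\[
C\|\beta\|_\infty\|\psi\|_{C^2}\int F_*\int\tilde b\min\{1,\vartheta^2\la v_*\ra^2\}\d\sigma\d v_*,
\]
with $C$ independent of $n$ and of $r\le1$. The inner integral is at most $C\la v_*\ra^{2s}$.
\end{lemma}

\begin{proof}
For $r\le1$ we have $\Phi_r\le1+|z|^{\min\{\gamma,0\}}$, which is uniformly locally integrable. Also
\begin{equation}\label{mono}
0\le\tau_1^{-3}\Phi_r(|z|/\tau_1)-\Phi_r(|z|)\le C\vartheta^2\Phi_r(|z|),
\end{equation}
and the same holds for $\min\{\Phi_r,n\}$. Since $0\le F\beta'\le\beta$, this bounds the first term.

For the second term, \eqref{cov} gives $\int\Phi_r|\overline{\psi'-\psi}|\d v\le C\|\psi\|_\infty$. If $\vartheta\la v_*\ra\le1$, the integrand vanishes unless $|v-v_*|\le C\la v_*\ra$, and hence unless $|v|\le C$. Taylor's formula then improves the bound to $C\vartheta^2\la v_*\ra^2\|\psi\|_{C^2}$.
\end{proof}

Next we write the Coulomb force through a nonnegative stress, as in \cite{Se2}. Let $\mathcal G$ be the mean-zero Green function of $-\Delta$ on $\T^3$. Choose a smooth nonincreasing $\chi_0$, equal to $1$ near $0$ and supported in $[0,1/4)$, and set
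\[
\mathcal G_n^\sharp(r)=\frac{\chi_0(r)}{4\pi\sqrt{r^2+n^{-2}}},\qquad n\in\mathbb N\cup\{\infty\}.
\]
Then $\mathcal G^\flat=\mathcal G-\mathcal G^\sharp_\infty(|\cdot|)$ is smooth. Put $\mathcal G_n=\mathcal G_n^\sharp(|\cdot|)+\mathcal G^\flat$ and $k_n(z)=-|z|(\mathcal G_n^\sharp)'(|z|)$, so that $0\le k_n\le\mathcal G_n+C$. For $\varrho\ge0$ define
\[
\mathbb S_n[\varrho](x)=\frac12\int_0^1\!\!\int k_n(z)\frac{z\otimes z}{|z|^2}\,\varrho(x+(1-\tau)z)\,\varrho(x-\tau z)\d z\d\tau\ \ge0 .
\]

\begin{lemma}\label{lemC}
Let $\varrho\ge0$ have unit mass. For $n<\infty$,
\[
\varrho\,\nabla\mathcal G_n*\varrho=\dv\mathbb S_n[\varrho]+\varrho\,\nabla\mathcal G^\flat*\varrho .
\]
If $E=-\nabla\mathcal G*\varrho\in L^2$, then $\int\tr\mathbb S_\infty[\varrho]\le C+\|E\|_2^2$ and
\[
\dv\mathbb M(E)+E=-\dv\mathbb S_\infty[\varrho]-\varrho\,\nabla\mathcal G^\flat*\varrho .
\]
\end{lemma}

\begin{proof}
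Test with a vector field $\xi$, symmetrize the double integral, and write $\xi(x)-\xi(y)$ as an integral along the segment from $y$ to $x$. This proves the first identity, and the second one for smooth $\varrho$.

In general, use mollifications $\varrho_j$ and the classical identity $\iint\mathcal G(x-y)\varrho(x)\varrho(y)=\|E\|_2^2$. The fields converge in $L^2$. By Scheff\'e's lemma, $(\mathcal G+C)\varrho_j\otimes\varrho_j$ converges in $L^1$, and therefore so does $\mathbb S_\infty[\varrho_j]$.
\end{proof}

Serre's inequality \cite[Theorem 2.3]{Se1} states in particular that
\begin{equation}\label{Serre}
\int_{\R^4}(\det\mathbb A)^{1/3}\le C\|\dv\mathbb A\|_{L^1}^{4/3}
\end{equation}
for every smooth compactly supported field $\mathbb A$ of nonnegative symmetric $4\times4$ matrices. Define
\[
\mathcal J(F)=\Big(\det\int(1,v)\otimes(1,v)F\d v\Big)^{1/3}=\rho_F^{4/3}(\det\Theta_F)^{1/3},
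\]
where $\Theta_F$ is the covariance matrix of $F/\rho_F$.

\begin{lemma}\label{lemS}
(1) Suppose that $\partial_t\rho_F+\dv m_F=0$ and $\partial_tm_F+\dv\mathbb P=\mathbf f$ on $(0,T)\times\T^3$, where $\mathbb P\ge\int v\otimes vF\d v$ is a symmetric matrix of measures. Suppose that $\rho_F$, $\tr\mathbb P$ and $|\mathbf f|$ have total mass at most $K$ at almost every time. Then
\[
\int_0^T\!\!\int\mathcal J(F)\le C_{K,T},\qquad\int_0^T\!\!\iint F^{17/15}\le C_{K,T}\Big(\int_0^T\!\!\int I(F)\Big)^{3/5}.
\]
(2) If $\int_{F\le N}F\d v\ge\rho_F/2$, then $\mathcal J(F)\ge c\rho_F^2N^{-2/3}$.
\end{lemma}

\begin{proof}
(1) Form the $4\times4$ matrix with blocks $\rho_F,m_F,\mathbb P$. Multiply it by a spatial cutoff equal to $1$ on a period cell and by a time cutoff of total variation $2$. The divergence of the product has mass at most $C_{K,T}$. Mollify and apply \eqref{Serre}. Monotonicity of the determinant and Fatou's lemma give the first bound.

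The Cram\'er--Rao inequality gives $I\ge\rho_F\tr\Theta_F^{-1}\ge\rho_F(\det\Theta_F)^{-1/3}$, so $\rho_F^{7/6}\le(\mathcal JI)^{1/2}$. The Sobolev inequality $\|F\|_{L^3_v}\le CI$ gives $\int F^{17/15}\d v\le C\rho_F^{14/15}I^{1/5}\le C\mathcal J^{2/5}I^{3/5}$. H\"older's inequality yields the second bound.

(2) Let $G=F\one_{F\le N}$. By Chebyshev's inequality, half the mass of $G$ lies in an ellipsoid of volume $C(\det\Theta_G)^{1/2}$. Hence $\det\Theta_G\ge c(\rho_F/N)^2$. Finally, $\mathcal J(F)\ge\mathcal J(G)$.
\end{proof}

\subsection{Estimates on the Collision Term}

In this subsection $F=F(v)\ge0$ has finite mass and energy, $0<r\le1/2$, and $\mathcal B$ is the unit ball centred at $(10,0,0)$. Fix three smooth functions:
\begin{itemize}
\item $f_1>0$ on $\R^3$, with $f_1(v)=|v|^{-5}$ for $|v|\ge1/2$;
\item $\chi_1$, equal to $0$ on $[0,1]$ and to $1$ on $[20,\infty)$, and strictly increasing in between;
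\item $X$, nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}
For $L\ge3$ put
\[
\chi(\xi)=\chi_1(\xi)X\Big(\frac{\log\xi}L\Big)^2,\qquad w(v)=|v|^2\chi(|v|),\qquad
\hat w(v)=\la v\ra^2\min\Big\{1,\Big(\frac{e^{2L}}{\la v\ra}\Big)^{1-s}\Big\}.
\]
Then $\hat w\ge1$ and, uniformly in $L$,
\begin{equation}\label{wprop}
|\nabla^jw|\le C\la v\ra^{-j}\hat w\quad(j\le3),\qquad f_1\hat w\le C,\qquad\int f_1\hat w\d v\le CL .
\end{equation}

The next lemma describes the recoil cascade. Its right-hand side is linear in the moments of $F$, so it can be integrated in $x$ with no bound on the density.

\begin{lemma}\label{cascade}
Let $\kappa>0$, $f=\kappa f_1$ and $U=(f-F)_+$. Then, uniformly in $n\ge2$,
\begin{align*}
-\int_{F<f}Q_n^r(F,F)\,w\d v\le{}&-c\rho_F\int_{\mathcal B}U\d v+\frac{C\rho_F}{\sqrt L}\Big(\kappa+\int_{|v|\ge e^L/2}Uw\d v\Big)\\
&+C\kappa L\Big(\kappa+\int(|v|+|v|^2)F\d v\Big).
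\end{align*}
\end{lemma}

\begin{proof}
Write $y=v_*$ and $y'=v'_*$. Call the target $y$ slow if $|y|\le1/8$, and fast otherwise. Define
\[
\mathcal L_y^*\psi(v)=\Phi_r(|v-y|)\int b_n\big[\psi(v')-\psi(v)+\one_{|y|\le1/8}\,\psi(y')\big]\d\sigma,
\]
and let $\mathcal L_y$ be the adjoint, computed from \eqref{cov}. If $y$ is slow and $\psi$ vanishes on $|v|<7/8$, only $|v-y|\ge3/4$ contributes, and there $\Phi_r=1$.

We record two bounds. First, if $|y|\le\la v\ra/8$, then $|v'-v|\le\frac45\la v\ra$. Taylor's formula then gives
\begin{equation}\label{tay}
\big|\overline{g(v')-g(v)}\big|\le C\vartheta^2\hat w(v)\qquad\text{whenever }|\nabla^jg|\le\la\cdot\ra^{-j}\hat w\text{ for }j=1,2 .
\end{equation}
Second, if $y$ is slow and $|y'|\ge7/8$, then $\tau_2|v-y|\ge3/4$, so $\la y'\ra\le C\tau_2\la v\ra$ and $\hat w(y')\le C\tau_2^{1+s}\hat w(v)$. Since $1+s>2s$,
\begin{equation}\label{rec}
\int b\,\one_{|y'|\ge7/8}\,\hat w(y')\d\sigma\le C\hat w(v).
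\end{equation}

Step 1. \emph{Reduction to a linear operator.} Let $\psi=w\one_{F<f}$ and $\underline F=\min\{F,f\}=f-U$. We have
\[
\int Q^r_n(F,F)\psi\d v=\iiint\Phi_rb_nF(v)F(y)\big(\psi(v')-\psi(v)\big).
\]
In the loss term $F(v)=\underline F(v)$. In the gain term split $F(v)$ into $\underline F(v)$ and $(F-\underline F)(v)$, and exchange the names of the particles in the second part. That part becomes
\[
F(v)(F-\underline F)(y)\psi(y')\ge\one_{|y|\le1/8}\big(\underline F(v)F(y)\psi(y')-f(v)f(y)w(y')\big).
\]
By \eqref{rec} and \eqref{wprop}, the last product contributes at most $C\kappa^2L$. Where $U(v)>0$ we have $\psi(v)=w(v)$, and $\psi\le w$ everywhere. Hence $U\mathcal L_y^*\psi\le U\mathcal L_y^*w$, and we obtain
\begin{equation}\label{red}
-\int Q_n^r(F,F)\psi\le\int F(y)Y(y)\d y+C\kappa^2L,\qquad Y(y)=\int\big[w\,(\mathcal L_yf)_-+U\mathcal L_y^*w\big]\d v .
\end{equation}

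Step 2. \emph{A target at rest.} With $\xi=|v|$,
\[
\mathcal L_0^*w(v)=\xi^2\sum_{i=1,2}\int b_n\tau_i^2\big(\chi(\tau_i\xi)-\chi(\xi)\big)\d\sigma .
\]
This is nonpositive for $\xi\le e^L$, and at most $-c$ for $8\le\xi\le12$. For $\xi>e^L$ and $0<\tau<1$, the Lipschitz bound on $X$ gives
\[
\chi(\tau\xi)-\chi(\xi)\le C\big(|\log\tau|+|\log\tau|^2\big)\big(L^{-1}\sqrt{\chi(\xi)}+L^{-2}\big)\one_{\tau\xi\le e^{2L}} .
\]
We use $L^{-1}\sqrt\chi\le L^{-1/2}\chi+L^{-3/2}$ and $\xi^2\one_{\tau\xi\le e^{2L}}\le C\tau^{s-1}\hat w(v)$. The integrals $\int b\,\tau_i^{1+s}(|\log\tau_i|+|\log\tau_i|^2)\d\sigma$ are finite. Therefore
\begin{equation}\label{rest}
\mathcal L_0^*w\le-c\one_{8\le|v|\le12}+CL^{-1/2}w\one_{|v|\ge e^L}+CL^{-3/2}\hat w .
\end{equation}

Step 3. \emph{Slow targets.} We have $\mathcal L_y^*[w(\cdot-y)]=(\mathcal L_0^*w)(\cdot-y)$. The difference $w-w(\cdot-y)$ vanishes on $|v|<7/8$, and its derivatives of order $j\le2$ are bounded by $C|y|\la v\ra^{-j}\hat w$. By \eqref{tay}, \eqref{rec} and \eqref{rest},
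\[
\mathcal L_y^*w\le-c\one_{\mathcal B}+CL^{-1/2}w\one_{|v|\ge e^L/2}+C(L^{-3/2}+|y|)\hat w .
\]
For $|v|\ge1$, \eqref{cov} gives
\[
\mathcal L_yg(v)=\int b_n\big[\tau_1^{-3}\overline{g(v_1)}+\tau_2^{-3}\overline{g(v_2)}-g(v)\big]\d\sigma .
\]
This vanishes for $g=|\cdot-y|^{-5}$, because $\tau_1^2+\tau_2^2=1$. The function $g=f_1-|\cdot-y|^{-5}$ satisfies $|\nabla^jg|\le C|y||\cdot-y|^{-6-j}$ at distance at least $7/8$ from $y$. Taylor's formula for $v_1$ and the identity $|v_2-y|=|v-y|/\tau_2$ then give $|\mathcal L_yf_1|\le C|y|f_1$ on $|v|\ge1$. Since $U\le f$,
\begin{equation}\label{slow}
Y(y)\le-c\int_{\mathcal B}U+CL^{-1/2}\Big(\kappa+\int_{|v|\ge e^L/2}Uw\Big)+C\kappa L|y| .
\end{equation}

Step 4. \emph{Fast targets.} Here $\overline{w(v')-w(v)}\le C\vartheta^2|y|^2\hat w(v)$. For $|y|\le\la v\ra/8$ this follows from \eqref{tay}. Otherwise it follows from Taylor's formula with $|\nabla w|\le C\la v\ra$ and $|\nabla^2w|\le C$.

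Likewise $\overline{f_1(v_1)}-f_1(v)\ge-C\vartheta^2|y|^2f_1(v)$. If $18\vartheta|y|\le1$, then $|v_1-v|\le\la v\ra/2$ and Taylor's formula applies. Otherwise it suffices that $f_1(v_1)\ge0$. With \eqref{mono} and \eqref{wprop} we get
\[
Y(y)\le C\kappa|y|^2\int\Phi_r(|v-y|)f_1\hat w\d v\le C\kappa L|y|^2 .
\]
As $\int_{\mathcal B}U\le C\kappa$, \eqref{slow} holds for fast targets with $|y|^2$ in place of $|y|$. Inserting these bounds in \eqref{red} proves the lemma.
\end{proof}

The next lemma shows that a concentrated distribution dissipates entropy quickly if some fast particles are present. It uses the angular singularity in an essential way.

\begin{lemma}\label{heating}
Suppose that $\rho_F\le K$ and that $F\ge\kappa_0$ on at least half of $\mathcal B$, where $0<\kappa_0\le K$. Let $N=2+\log_2(K/\kappa_0)$. There are constants $c_1,C_1>0$ such that, for $0<\delta\le c_1/N$,
\[
\int_{\{|v|\le1,\ F>C_1N\delta^{-3}\rho_F\}}F\d v\le\frac{CN\delta^{2s}}{\kappa_0}D^r(F).
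\]
\end{lemma}

\begin{proof}
Fix $v$ in the domain of integration. Let $\mathbf P$ be the measure $\d v_*\d\sigma$ on $\{v_*\in\mathcal B,\ \delta\le\vartheta\le2\delta\}$, divided by its total mass, which is comparable to $\delta^2$. On this set $8\le|v-v_*|\le12$ and $\Phi_r=1$.

By Markov's inequality, $\mathbf P(\kappa_0\le F_*\le K)\ge1/4$. So there is $l\ge\kappa_0$ with $\mathbf P(l\le F_*<2l)\ge1/(4N)$. The point $v'_*$ lies within $12\delta$ of $\mathcal B$. The first formula in \eqref{cov}, with the particles exchanged, therefore gives $\mathbf P(F'_*\ge2l)\le\mathbf P(F_*\ge2l)+C\delta$. For small $c_1$,
\[
\mathbf P(F_*\ge l,\ F'_*<2l)\ge\mathbf P(F_*\ge l)-\mathbf P(F_*'\ge2l)\ge\frac1{8N}.
\]

We claim that the law of $v'$ has density at most $C\delta^{-3}$. Write $v'=v-\xi\mathbf n$, with $\mathbf n\in\mathbb S^2$ and $\xi=(v-v_*)\cdot\mathbf n\in[3\delta,12\delta]$. Then $\d\sigma=4\tau_2\d\mathbf n$. Integrating first over the component of $v_*$ orthogonal to $\mathbf n$, we find for $g\ge0$
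\[
\int g(v')\d\mathbf P\le C\delta^{-1}\int_{\mathbb S^2}\int_{3\delta}^{12\delta}g(v-\xi\mathbf n)\d\xi\d\mathbf n\le C\delta^{-3}\int g .
\]
This proves the claim. For large $C_1$ it gives $\mathbf P(F'>F(v)/8)\le1/(16N)$.

Hence, with probability at least $1/(16N)$, both $F_*\ge\kappa_0$ and $F'F'_*\le FF_*/4$ hold. It follows that
\[
\iint\Phi_rb\,\big(\sqrt{F'F'_*}-\sqrt{FF_*}\big)^2\d v_*\d\sigma\ge cN^{-1}\delta^{-2s}\kappa_0F(v).
\]
Integration in $v$ completes the proof.
\end{proof}

\section{The a Priori Estimates}\label{sec-ap}

In this section $F$ is an entropy solution with parameter $\nu\in[0,1]$, its datum satisfies \eqref{data} and \eqref{tail}, and $T>0$ is fixed. From \eqref{S3}, the integral of \eqref{S4}, and Lemmas \ref{lemC} and \ref{lemS}, we have
\begin{equation}\label{basic}
\begin{aligned}
\esssup_{0<t<T}\Big\{\iint F|\log F|+\int\big(e_F+\rho_F\log^+\rho_F+|E|^2\big)+\tr\mathfrak R_t(\T^3)\Big\}&\\
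+\int_0^T\!\!\int\big(\e^{-1}D(F)+\nu I(F)+\mathcal J(F)\big)&\le C .
\end{aligned}
\end{equation}
The bound on $\rho_F\log^+\rho_F$ is Jensen's inequality. For $V\ge R_0$ put $F_V(t,x,v)=V^3F(t,x,Vv)$. Then $\rho_{F_V}=\rho_F$, $e_{F_V}\le e_F$, and for $\beta\in\mathscr B$
\begin{equation}\label{scaled}
\Big(\partial_t+Vv\cdot\nabla_x+\frac EV\cdot\nabla_v-\frac\nu{V^2}\Delta_v\Big)\beta(F_V)\ge\omega\,\beta'(F_V)Q^r(F_V,F_V),\qquad\omega=\frac{R_0^\gamma}\e,\quad r=\frac{R_0}V .
\end{equation}
Moreover $D(F)=R_0^\gamma D^r(F_V)$.

\subsection{Averaging at Large Velocities}

We need a velocity averaging estimate in the spirit of \cite{GLPS}, with explicit dependence on the speed.

\begin{lemma}\label{mixing}
Let $R\ge R_0$ and $\beta\in\mathscr B$ with $\beta\le1$. Let $\varphi\ge0$ be supported in a fixed ball, with $\|\varphi\|_{C^2}\le1$. Then the spatial Fourier coefficients of $A=\int\beta(F_R)\varphi\d v$ satisfy
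\[
\sum_{|\xi|\ge N}\int_0^T|\hat A(t,\xi)|^2\d t\le C(1+\omega)(RN)^{-1/4},\qquad N\ge1 .
\]
\end{lemma}

\begin{proof}
Let $\psi(t,x,v)$ be smooth; it need not vanish at $t=0$ or $t=T$. Test \eqref{scaled} with $(\|\psi\|_\infty\pm\psi)\varphi$, discard $\mathcal R_\beta\ge0$, and use Lemma \ref{lemAV} and \eqref{basic}. This gives
\begin{equation}\label{transport}
\Big|\int_0^T\!\!\iint\beta(F_R)\varphi\,(\partial_t+Rv\cdot\nabla_x)\psi\Big|\le C(1+\omega)\sup_{t,x}\|\psi(t,x,\cdot)\|_{C^2}.
\end{equation}
By approximation, \eqref{transport} also holds if $\psi$ is only Lipschitz in time.

Fix a smooth radial cutoff supported in $\frac12\le|\xi|\le4$ and equal to $1$ on $1\le|\xi|\le2$. For $j\ge0$, let $P_j$ be the Fourier multiplier in $x$ given by its dilation by $2^j$. Put $g=P_j^2A$, extended by zero outside $(0,T)$, and
\[
\Omega=2^jR,\qquad t_0=\Omega^{-3/4},\qquad\psi(t,x,v)=\int_0^\infty e^{-\tau/t_0}g(t+\tau,x+R\tau v)\d\tau .
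\]
Then $(\partial_t+Rv\cdot\nabla_x)\psi=\psi/t_0-g$. Since $A$ is bounded, $\|\psi\|_{C^2_v}\le Ct_0(1+t_0\Omega)^2\le C\Omega^{-1/4}$.

The space-time Fourier transform of $\psi/t_0$ is that of $g$ divided by $1-2\pi it_0(\xi_0+Rv\cdot\xi)$. Integrating in $v$ over the support of $\varphi$ gives $\|\varphi^{1/2}\psi/t_0\|_{L^2}\le C(t_0\Omega)^{-1/2}\|P_jA\|_{L^2}$. By \eqref{transport},
\[
\|P_jA\|_{L^2}^2=\int_0^T\!\!\iint\beta(F_R)\varphi g\le C\Omega^{-1/8}\|P_jA\|_{L^2}+C(1+\omega)\Omega^{-1/4}.
\]
Absorb the first term on the right and sum over $2^j\ge N/2$.
\end{proof}

\subsection{A Lower Bound Outside a Set of Small Mass}

Let $L_0=C_0R_0^6\e^{-2}\eta^{-1}$, where $C_0$ is a large constant depending only on $k$ and $b$.

\begin{proposition}\label{lower}
Let $L\ge L_0$, $V=L^2$, $\kappa=L^{-k-5}$ and $f=\kappa f_1$. Let $\mathcal O_L$ be the set of $(t,x)\in(0,T)\times\T^3$ at which $F_V<f/4$ on more than half of $\mathcal B$. Then
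\[
\iint_{\mathcal O_L}\rho_F\d x\d t\le CL^{-1/2}.
\]
\end{proposition}

\begin{proof}
The choice of $L_0$ ensures that $r=R_0/V\le1/2$ and $L^{-1/2}\le\omega\le L^{1/2}$. On the support of $w$, \eqref{tail} gives $F_V|_{t=0}\ge c\eta V^{-2}L^{-k}|v|^{-5}\ge f$.

Step 1. \emph{An inequality for the deficit.} The barrier depends on $v$, so we superpose renormalizations at constant levels. Let $\Psi_0$ be smooth and convex, with $\Psi_0(0)=1$, positive on $[0,1)$ and zero on $[1,\infty)$. Let $0\le\zeta\in C_c^\infty((\frac12,1))$ have integral one. Then $\Psi(z)=\int\Psi_0(z/\tau)\zeta(\tau)\d\tau$ is convex, vanishes on $[1,\infty)$, and has $\Psi(1/4)>0$. Put
\[
W=\Psi(F_V/f),\qquad Z(t)=\iint Wf_1w\d v\d x .
\]
Apply \eqref{scaled} with $\beta=1-\Psi_0(\cdot/l)$ and the test function $\psi_l=w\,\zeta(l/f)$, and integrate over $l>0$. Only a compact range of $l$ contributes, and
\[
\int\Psi_0(F_V/l)\psi_l\d l=Wfw,\qquad\int l^{-1}\Psi_0'(F_V/l)\psi_l\d l=\Psi'(F_V/f)w .
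\]
Also $\int(|\nabla\psi_l|+|\Delta\psi_l|)\d l\le Cf\hat w$, so the terms containing $E$ and $\nu$ contribute at most $C\kappa L/V$.

Split $b=b_n+(b-b_n)$. For the second part, $\mathcal R_\beta$ has the favourable sign, and the other two terms of \eqref{AVdec} tend to zero by Lemma \ref{lemAV}. Since $Z(0)=0$, for almost every $t$
\[
\kappa Z(t)\le\omega\limsup_{n\to\infty}\int_0^t\!\!\iint\Psi'(F_V/f)\,Q_n^r(F_V,F_V)\,w+C\kappa L^{-1}.
\]
Now $-\Psi'(z)=\int_0^1\one_{z<\tau}\Psi''(\tau)\d\tau$ and $\Psi(z)=\int_0^1(\tau-z)_+\Psi''(\tau)\d\tau$. Apply Lemma \ref{cascade} with $\tau\kappa$ in place of $\kappa$, and integrate against $\Psi''(\tau)\d\tau$. Since $\int(|v|+|v|^2)F_V\d v\le2e_F/V$, we obtain
\begin{equation}\label{deficit}
Z(t)+c\,\omega\int_0^t\!\!\int\rho_F\int_{\mathcal B}W\le\frac{C\omega}{\sqrt L}\Big(1+\int_0^t\!\!\int\rho_F\int_{|v|\ge e^L/2}Wf_1w\Big).
\end{equation}

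Step 2. \emph{The top of the range.} Take a smooth partition of unity $\sum_j\varphi_0(2^{-j}v)=1$, with $\varphi_0\ge0$ supported in $\frac12\le|v|\le2$. The last velocity integral in \eqref{deficit} is at most
\[
A=\sum_{e^L/4\le2^j\le2e^{2L}}A_j,\qquad A_j=\int Wf_1w\,\varphi_0(2^{-j}v)\d v .
\]
The sum has at most $CL$ terms, and $\int A\d x\le Z$. Each term can be written as
\[
A_j=\int\frac{\d l}l\int\Psi_0\Big(\frac{F_{2^jV}}{2^{3j}l}\Big)\varphi_{j,l}\d v,\qquad
\varphi_{j,l}(v)=2^{3j}\varphi_0(v)\Big[f_1w\,\frac lf\,\zeta\Big(\frac lf\Big)\Big](2^jv).
\]
The functions $\varphi_{j,l}$ are uniformly bounded in $C^2$. They vanish unless $\log l$ lies in an interval of bounded length. Lemma \ref{mixing}, with $R=2^jV\ge e^L$ and $N=1$, shows that $\tilde A_j=A_j-\int A_j\d x$ satisfies
\[
\|\tilde A_j\|_{L^2_{t,x}}\le CL^{1/4}e^{-L/8},\qquad\|\tilde A_j\|_\infty\le C .
\]
By \eqref{basic}, the set $\{\rho_F>e^{L/16}\}$ carries mass at most $C/L$. Hence
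\[
\int_0^T\!\!\int\rho_F|\tilde A_j|\le CL^{1/4}e^{-L/16}+C/L\le C/L .
\]
Summing over $j$ and using $\int\rho_F\d x=1$, we get $\int_0^t\!\int\rho_FA\le C+\int_0^tZ$.

Step 3. Insert this bound in \eqref{deficit}. Since $\omega\le\sqrt L$, Gronwall's inequality gives $Z\le C$. Consequently
\[
\int_0^T\!\!\int\rho_F\int_{\mathcal B}W\le CL^{-1/2}.
\]
On $\mathcal O_L$ we have $\int_{\mathcal B}W\ge\frac12|\mathcal B|\Psi(1/4)$, and the proposition follows.
\end{proof}

\subsection{Gain of Integrability}

\begin{proposition}\label{gain}
The estimate \eqref{Lp} holds uniformly in $\nu\in[0,1]$.
\end{proposition}

\begin{proof}
Let $\alpha=s/(10(k+7))$, and let $K$ be such that $L=K^\alpha\ge L_0$. Take $V$ and $\kappa$ from Proposition \ref{lower}, and put
\[
\mathfrak m(t,x)=\int_{F>K^{1/5}\rho_F}F\d v .
\]
At points of $\{\rho_F\le K\}\setminus\mathcal O_L$, apply Lemma \ref{heating} to $F_V$ with $\kappa_0=11^{-5}\kappa/4$ and $\delta=K^{-1/20}$. Here $N\le C\log K$. For large $C_0$ we thus have $\delta\le c_1/N$ and $C_1N\delta^{-3}\le K^{1/5}$. Also $\delta^{2s}=L^{-k-7}$. Using $V^3F\ge F$, and bounding the mass in $|v|>V$ by the energy, we find
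\[
\mathfrak m\le V^{-2}e_F+CL^{-2}(\log K)\,D^r(F_V).
\]
By \eqref{basic}, $\iint D^r(F_V)\le C/\omega\le C\sqrt L$. On $\mathcal O_L$ we use $\mathfrak m\le\rho_F$ and Proposition \ref{lower}. Altogether,
\begin{equation}\label{badmass}
\iint_{\rho_F\le K}\mathfrak m\d x\d t\le CK^{-\alpha/2}.
\end{equation}

Suppose that $K/2<\rho_F\le K$. Either $\rho_F\le2\mathfrak m$, or Lemma \ref{lemS}(2) gives $\mathcal J(F)\ge c\rho_F^{4/3}K^{-2/15}\ge cK^{1/5}\rho_F$. By \eqref{basic} and \eqref{badmass}, the set $\{K/2<\rho_F\le K\}$ therefore carries space-time mass at most $CK^{-\alpha/2}$. Summing over the levels $2^jK$ gives the same bound for $\{\rho_F>K\}$. Together with \eqref{badmass}, this yields
\[
\int_0^T\!\!\iint_{F>K^{6/5}}F\le CK^{-\alpha/2}\qquad\text{for }K^\alpha\ge L_0 .
\]
The left-hand side never exceeds $T$, so it is at most $C\sqrt{L_0}\,K^{-\alpha/2}$ for all $K\ge1$. Since $p-1=\alpha/3<5\alpha/12$, integration over the levels proves \eqref{Lp}.
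\end{proof}

\section{Global Existence}\label{sec-ex}

Here $\e$, $R_0$ and $F_0$ are fixed, and constants may depend on them. We first construct entropy solutions with $\nu>0$, and then let $\nu\to0$.

\subsection{Approximate Solutions}

Fix $\nu>0$ and let $\mu$ be the standard Gaussian. As in \cite{DL88}, consider
\begin{equation}\label{app}
(\partial_t+v\cdot\nabla_x+E_n\cdot\nabla_v-\nu\Delta_v)F_n=\frac{Q_n(F_n,F_n)}{\e(1+\rho_n/n)},\qquad E_n=-\lambda\nabla\mathcal G_n*\rho_n .
\end{equation}
Here $\rho_n=\rho_{F_n}$, and $Q_n$ has the bounded kernel $\min\{\Phi,n\}b_n$. The datum is $\min\{F_0,n\}\one_{|v|\le n}+\mu/n$, normalized to unit mass. By dominated convergence, its mass, momentum and entropy densities converge in $L^1$ to those of $F_0$. Its energy, computed with $\mathcal G_n$, converges to $\mathcal E(0)$.

The right-hand side of \eqref{app} is globally Lipschitz in $L^1$, and its loss part is at most $C_nF_n$. It grows at most linearly in each $L^1(\la v\ra^j)$ and, by \eqref{cov}, in $L^\infty$. The field is bounded with all its $x$-derivatives and is a Lipschitz function of $F_n\in L^1$. For the linear equation, the weighted energy estimate controls $\la v\ra^j\nabla_vF_n$ in $L^2$. Thus the solution depends on the field in $L^1$ with Lipschitz constant $O(\sqrt t)$. The contraction principle gives a nonnegative local solution, and the linear bounds make it global.

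Comparison with $c\exp(-Ct-|v|^2)$ gives $|\log F_n|\le C_{n,T}\la v\ra^2$. This justifies the usual multiplications. Hence $F_n$ satisfies the analogue of \eqref{S1}, the local balance laws for mass, momentum and entropy, and the global energy identity. Lemmas \ref{lemC} and \ref{lemS} then give bounds independent of $n$ on the energy, the entropy, $\iint I(F_n)$ and $\|F_n\|_{L^{17/15}}$.

\subsection{Passage to the Limit}

\begin{lemma}\label{compact}
Let $F_n$ be either the solutions of \eqref{app} with fixed $\nu>0$, or entropy solutions with datum $F_0$ and parameters $\nu_n\to\nu=0$. Then a subsequence converges in $L^1$, on every bounded time interval, to an entropy solution with parameter $\nu$.
\end{lemma}

\begin{proof}
In the first case $F_n$ is bounded in $L^{17/15}$. In the second it is bounded in $L^p$, by Proposition \ref{gain}.

Step 1. \emph{Strong compactness.} We claim that $\|F_n(\cdot,\cdot,\cdot+z)-F_n\|_{L^1}\to0$ as $z\to0$, uniformly in $n$. In the first case this follows from the bound on $I(F_n)$.

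In the second case we use the estimate of Alexandre--Desvillettes--Villani--Wennberg \cite{ADVW}. It states that $\sqrt F$ is bounded in $H^s_{\rm loc}(\R^3_v)$ if
\[
\rho_F\ge1/N\qquad\text{and}\qquad e_F+\int F|\log F|\d v+D(F)\le N .
\]
Such functions $F$ form a relatively compact subset of $L^1_v$. The set of $(t,x)$ where the second condition fails has measure at most $C/N$, and $\rho_n$ is uniformly integrable. So the points where either condition fails carry a mass that tends to zero as $N\to\infty$, uniformly in $n$. This proves the claim.

Let $\beta(z)=z/(1+z)$ and $0\le\varphi\in C_c^2$. The proof of Lemma \ref{mixing}, with $R=R_0$, applies to both sequences. It controls the high spatial frequencies of $\int\beta(F_n)\varphi\d v$, and \eqref{transport} bounds each Fourier coefficient in $BV(0,T)$. These averages are therefore compact in $L^2$. By the claim, $\beta(F_n)$ is compact in $L^1_{\rm loc}$.

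Along a subsequence, $F_n\to F$ almost everywhere and in $L^1(\la v\ra^j)$ for every $j<2$. Also $\rho_n\to\rho_F$ almost everywhere, and $E_n\to E$ in $L^1$.

Step 2. \emph{The kinetic and entropy inequalities.} The first two terms of \eqref{AVdec} converge by Lemma \ref{lemAV} and dominated convergence, since $2s<2$. Fatou's lemma applies to $\mathcal R_\beta$. This proves \eqref{S1}.

The $L^p$ bound and the energy bound make $F_n|\log F_n|^2$ uniformly integrable and tight. By the Cauchy--Schwarz inequality, the same is true of $\la v\ra F_n\log F_n$, which therefore converges in $L^1$. Lower semicontinuity of $D$ and $I$ gives \eqref{S4}.

Step 3. \emph{Momentum and energy.} In the first case put $\mathfrak R_n=0$. In the second, read $\mathcal G_\infty,k_\infty,\mathbb S_\infty$ for $\mathcal G_n,k_n,\mathbb S_n$. By Lemma \ref{lemC},
\[
\partial_tm_{F_n}+\dv\mathbb P_n=-\lambda\rho_n\nabla\mathcal G^\flat*\rho_n,\qquad\mathbb P_n=\int v\otimes vF_n\d v+\lambda\mathbb S_n[\rho_n]+\mathfrak R_n .
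\]
The left-hand side of the energy inequality equals
\[
\frac12\tr\mathbb P_n(t)(\T^3)+\frac\lambda2\iint\Big(\mathcal G_n-\frac12k_n\Big)(x-y)\,\rho_n(x)\rho_n(y)\d x\d y,
\]
and $\mathcal G_n-\frac12k_n\ge-C$. Along a subsequence, $\mathbb P_n$ converges weakly-$*$ to some $\mathbb P$ in $L^\infty(0,T;\mathcal M(\T^3))$. By Fatou's lemma,
\[
\mathfrak R:=\mathbb P-\int v\otimes vF\d v-\lambda\mathbb S_\infty[\rho_F]\ge0 .
\]
Integrate the energy inequality against a nonnegative function of time and use Fatou's lemma again. This gives \eqref{S3}, and in particular $E\in L^\infty_tL^2_x$. Passing to the limit in the balance laws and using Lemma \ref{lemC} gives \eqref{S2}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm1}.}]
The first case of Lemma \ref{compact} gives an entropy solution for each $\nu\in(0,1]$. The second case then gives one for $\nu=0$. The estimate \eqref{Lp} is Proposition \ref{gain}.
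\end{proof}

\section{Limit to the Compressible Euler--Poisson System}\label{sec-lim}

We now take $\nu=0$ and assume the hypotheses of Theorem \ref{thm2}. Since $\mathcal H(0)\le1$, \eqref{data} holds with $K_0$ depending only on the fluid solution. Put $\mathbf c=v-u$, $\varsigma=\log(\rho(2\pi\theta)^{-3/2})$, and
\[
\Pi=\int\Big(\mathbf c\otimes\mathbf c-\frac{|\mathbf c|^2}3\mathbb I\Big)F\d v,\qquad q=\int\mathbf cF\Big(\log F-\varsigma+\frac32\Big)\d v .
\]

\subsection{The Relative Energy Inequality}

\begin{lemma}\label{relen}
For almost every $t\in(0,T)$,
\begin{align*}
&\mathcal H(t)+\frac12\tr\mathfrak R_t(\T^3)+\frac1\e\int_0^t\!\!\int\theta D(F)\\
&\qquad\le\mathcal H(0)+\int_0^t\!\!\int\Big[hD_t\theta+\nabla\theta\cdot q-\nabla u:\big(\Pi+\mathfrak R-\mathbb M(E-\bar E)\big)\Big].
\end{align*}
\end{lemma}

\begin{proof}
Expanding the definition gives
\[
\mathcal H=\mathcal E+\iint\theta F\log F-\int u\cdot m_F+\int\Big(\frac{|u|^2}2-\theta(\varsigma+1)-\bar\phi\Big)\rho_F+\int\Big(\rho\theta+\frac{|\bar E|^2}2\Big).
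\]
All coefficients are $C^1$, so we may apply \eqref{S2}--\eqref{S4} term by term. Leave aside $D(F)$, $\mathfrak R$ and the terms containing a field. With $\mathcal D=D_t+\mathbf c\cdot\nabla$, the remaining integrand is
\[
\int\big[F\log F\,\mathcal D\theta-F\,\mathbf c\cdot\mathcal Du-F\,\mathcal D(\theta(\varsigma+1))\big]\d v+\rho D_t\theta .
\]
By \eqref{EP}, $D_t\varsigma=0$ and $D_tu=\bar E-\frac52\nabla\theta-\theta\nabla\varsigma$. Hence the integrand equals
\[
\Big(h-\int\frac{|\mathbf c|^2}{2\theta}F\d v\Big)D_t\theta+\nabla\theta\cdot q-\nabla u:\int\mathbf c\otimes\mathbf cF\d v-\bar E\cdot(m_F-\rho_Fu).
\]
Since $D_t\theta=-\frac23\theta\dv u$, the first three terms add up to $hD_t\theta+\nabla\theta\cdot q-\nabla u:\Pi$.

It remains to collect the field terms. After integration in $x$, the momentum equation contributes $\nabla u:\mathbb M(E)-u\cdot E$. The term $-\bar\phi\rho_F$ contributes $\rho u\cdot E+m_F\cdot\bar E$, and $\frac12|\bar E|^2$ contributes $-\rho u\cdot\bar E$. Adding $-\bar E\cdot(m_F-\rho_Fu)$, we get
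\[
\int\Big[\nabla u:\mathbb M(E)+u\cdot\big(\bar E\dv E+E\dv\bar E-\bar E\dv\bar E\big)\Big]=\int\nabla u:\mathbb M(E-\bar E).
\]
The last step uses the polarized form of $\dv\mathbb M(\bar E)=\bar E\dv\bar E$. It is valid because $\bar E\in C^1$, $E\in L^2$ and $\dv E\in L^1$.
\end{proof}

\subsection{Estimates of the Fluxes}

We work with square roots, as in \cite{SR}. For $\Lambda\ge1$ let $X_\Lambda=\int_{F>e^\Lambda}\la v\ra F\log F\d v$.

\begin{lemma}\label{flux}
At almost every $(t,x)$,
\[
|\Pi|+|q|\le C\big(\sqrt{D(F)}+\sqrt\Lambda\,h+e^{-\Lambda/4}+X_\Lambda\big),\qquad\int\la v\ra^2|F-M|\d v\le C(\sqrt h+h).
\]
\end{lemma}

\begin{proof}
We use only that $B\ge c\min\{|z|,|z|^{-3}\}$ for $\vartheta\le\pi/2$, where $z=v-v_*$. Replace $F$ by $\rho^{-1}\theta^{3/2}F(u+\sqrt\theta v)$ and $\Lambda$ by $\Lambda+C$. This reduces the lemma to the case $M=\mu$.

Put $G=F/\mu$, $g=\sqrt G-1$ and $j(G)=G\log G-G+1$. Then $g^2\le j(G)$, so $\|g\|^2\le h$ in the norm of $L^2(\mu)$. Let $\mathcal T=\{\log G>2+|v|^2/8\}$. On $\mathcal T$ we have $j(G)\ge\frac12G\log G$. Thus
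\begin{equation}\label{T}
\int_{\mathcal T}F\big(\la v\ra^2+|\log F|\big)\le Ch,\qquad g^2\le Ce^{|v|^2/8}\ \text{ on }\mathcal T^c .
\end{equation}
Since $|G-1|\le2|g|+g^2$, this already gives the second assertion.

Let $\d\pi=\mu\mu_*\d v\d v_*\d\sigma$, with $\sigma$ ranging over the whole sphere, and let $\{g\}=g'+g'_*-g-g_*$. The function $\mathsf d=\sqrt{G'G'_*}-\sqrt{GG_*}$ is even in $\sigma$, and $\mathsf d-\{g\}=g'g'_*-gg_*$. Writing $D=D(F)$, we have
\begin{equation}\label{dd}
\int\min\{|z|,|z|^{-3}\}\mathsf d^2\d\pi\le CD,\qquad\|\mathsf d-\{g\}\|_{L^2(\pi)}\le Ch .
\end{equation}
We use two classical facts about the linearized operator with constant kernel \cite{Bo}. First, $\|g-Pg\|\le C\|\{g\}\|_{L^2(\pi)}$, where $P$ is the projection onto the collision invariants. Second, the components $\psi$ of $v\otimes v-\frac13|v|^2\mathbb I$ and of $v(|v|^2-5)$ are eigenfunctions with positive eigenvalues. So $\int\mu g\psi$ is a multiple of $\int\{g\}\{\psi\}\d\pi$, and \eqref{dd} gives
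\begin{equation}\label{lin}
\Big|\int\mu g\psi\Big|\le C(\sqrt D+h).
\end{equation}

Step 1. We claim that
\begin{equation}\label{quad}
\mathcal N:=\int_{\mathcal T^c}\mu g^2\la v\ra^3\le C(\sqrt D+h).
\end{equation}
By \eqref{T}, $\mathcal N\le C$, so we may assume $0<h\le1$. The region $|v|>h^{-1/15}$ contributes at most $Ch$. Consequently
\[
\mathcal N\le Ch^{4/5}\qquad\text{and}\qquad\mathcal N\le Ch+Ch^{-1/5}\|g-Pg\|^2 .
\]
The first bound proves \eqref{quad} if $D\ge h^{3/2}$.

Otherwise let $S=h^{-1/10}$. By \eqref{dd}, the integral of $\{g\}^2\d\pi$ over $S^{-1}\le|z|\le S$ is at most $C(S^3D+h^2)$. Over the complement it is at most
\[
C\iint_{|z|\notin[1/S,S]}\mu\mu_*g^2\le ChS^{-2}+Ce^{-cS^2}.
\]
Here we used \eqref{T}, and the fact that $|z|>S$ forces $|v|>S/2$ or $|v_*|>S/2$. Hence $\|g-Pg\|^2\le Ch^{6/5}$, and the second bound proves \eqref{quad}.

Since $G=1+2g+g^2$, the estimate of $\Pi$ follows from \eqref{T}, \eqref{lin} and \eqref{quad}.

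Step 2. We have $q=-\int\mu g\,v(|v|^2-5)+\int\mu v\,\mathfrak r$, where
\[
\mathfrak r=G\Big(\log G+\frac{3-|v|^2}2\Big)-\frac{3-|v|^2}2-g(5-|v|^2)=j(G)+\frac{5-|v|^2}2g^2 .
\]
On $\mathcal T^c$ we use the second expression and $j(G)\le Cg^2(1+\log^+G)$. They give $|\mathfrak r|\le Cg^2\la v\ra^2$, so \eqref{quad} applies. On $\mathcal T$ we use the first expression and $\la v\ra^2\le C\sqrt G$. They give $\mu|\mathfrak r|\le F(|\log F|+C)$. It remains to bound $\int_{\mathcal T}|v|F|\log F|$.

By \eqref{T}, the part where $|v|\le\sqrt\Lambda$ or $|\log F|\le\sqrt\Lambda|v|$ is at most $C\sqrt\Lambda h$. Elsewhere $|\log F|>\sqrt\Lambda|v|\ge\max\{\Lambda,|v|\}$. If $F>1$, this part is bounded by $X_\Lambda$. If $F<1$, then $F|\log F|\le2\sqrt F\le2e^{-(\Lambda+|v|)/4}$, which contributes $Ce^{-\Lambda/4}$.
\end{proof}

\subsection{Convergence}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}.}]
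Insert Lemma \ref{flux} in Lemma \ref{relen}, and use $C\sqrt D\le\theta D/(2\e)+C\e$. Since $\mathfrak R\ge0$, the term $\nabla u:\mathfrak R$ is bounded by $C\tr\mathfrak R$. Gronwall's inequality gives, for every $\Lambda\ge1$,
\[
\esssup_{0<t<T}\mathcal H+\frac1\e\int_0^T\!\!\int D(F)\le Ce^{C\sqrt\Lambda}\Big(\mathcal H(0)+\e+e^{-\Lambda/4}+\int_0^T\!\!\int X_\Lambda\Big).
\]
By the Cauchy--Schwarz inequality, the energy bound and Theorem \ref{thm1},
\[
\int_0^T\!\!\int X_\Lambda\le C\Big(\int_0^T\!\!\iint_{F>e^\Lambda}F|\log F|^2\Big)^{1/2}\le Ce^{-(p-1)\Lambda/4}\Big(\frac{R_0^3}{\e\sqrt\eta}\Big)^{1/2}.
\]
Choose $\Lambda=\frac8{p-1}\log\frac{2R_0}{\e\eta}$. Then this term and $e^{-\Lambda/4}$ are at most $C\e$, which proves \eqref{main}. Finally, \eqref{rate} follows from \eqref{main} and the second assertion of Lemma \ref{flux}.
\end{proof}

\end{document}
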